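\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\epsilon}
\newcommand{\del}{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Ricci curvature equations without concavity]{Complete conformal metrics with prescribed Ricci curvature relations, without concavity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gursky, Streets and Warren solved the $\sigma_k$-Ricci problem on every compact manifold with boundary, with both finite and infinite boundary data. We solve both problems for an arbitrary elliptic relation among the Ricci eigenvalues, assuming no concavity, convexity or homogeneity. In dimensions three and four the solutions are always classical, and they are smooth if the relation is. In higher dimensions they are $C^{1,\alpha}$. In every dimension $n\geq 9$ they can fail to be $C^2$, even for a smooth homogeneous function which agrees with $\sigma_k^{1/k}$ outside a thin cone.
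\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M^n,g)$ is a smooth compact connected Riemannian manifold with nonempty boundary and interior $M^\circ$, and $n\geq3$. For a metric $\hat g$ we write $\lambda(\hat g)\in\R^n$ for the eigenvalues of $-\hat g^{-1}\Ric(\hat g)$.

\begin{ques}
Which relations among the eigenvalues $\lambda(\hat g)$ can be realized by a conformal metric $\hat g=e^{2u}g$ that has given boundary values, or that is complete on $M^\circ$?
\end{ques}

For constant negative scalar curvature the complete metric was found by Loewner--Nirenberg \cite{LN} and Aviles--McOwen \cite{AM}. Following work of Gursky--Viaclovsky \cite{GV} and Guan \cite{Guan}, Gursky, Streets and Warren \cite{GSW} solved both problems for $\sigma_k(\lambda)=1$, $\lambda\in\Gamma_k^+$, on every $(M,g)$. Their theorems have since been extended to other functions of the Ricci and Schouten tensors, notably by Yuan \cite{Yuan} and Duncan--Nguyen \cite{DN1,DN2}. In these results the function is concave and is defined on a convex cone. Without concavity, Gonz\'alez, Li and Nguyen \cite{GLN} obtained locally Lipschitz solutions for homogeneous functions on Euclidean domains; see also the gradient estimates in \cite{CLL}. For the Ricci tensor we show that ellipticity alone suffices, on any $(M,g)$. Put $\one=(1,\dots,1)$.

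\begin{defn}
An \emph{elliptic relation} is a set $\Sigma=\del\mathcal U$ containing $\one$, where $\mathcal U\subset\R^n$ is open and invariant under permutations, and $\mathcal U+[0,\infty)^n\subset\mathcal U$. It is \emph{smooth} if it is a smooth hypersurface, and \emph{star-shaped} if $t\,\mathcal U\subset\mathcal U$ for all $t\geq1$.
\end{defn}

Given a positive function $\psi\in C^\infty(M)$, we study the equation
\begin{equation}\label{main}
\lambda(e^{2u}g)\in\psi\,\Sigma .
\end{equation}
A solution means a continuous viscosity solution, as defined in section 2. If $f$ is continuous, symmetric, nondecreasing in each variable and homogeneous of positive degree, with $f(\one)>0$, then $\{f=f(\one)\}$ is a star-shaped elliptic relation. This covers $\sigma_k$, extended by zero outside $\Gamma_k^+$. It also covers $\sum\lambda_i^3$, which gives a smooth relation, and the $j$-th smallest eigenvalue for any $j$. After scaling, $\sum\arctan\lambda_i=\Theta$ is a smooth elliptic relation for every $\Theta\in(0,n\pi/2)$.

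\begin{thm}\label{dirichlet}
For every elliptic relation $\Sigma$ and every $\varphi\in C^\infty(\del M)$, equation \eqref{main} has a solution $u\in C^{1,\alpha}(M)$ with $u=\varphi$ on $\del M$. It is unique if $\Sigma$ is star-shaped. If $n\leq4$, then $u\in C^{2,\alpha}(M)$, and $u\in C^\infty(M)$ when $\Sigma$ is smooth.
\end{thm}

\begin{thm}\label{complete}
For every elliptic relation $\Sigma$, equation \eqref{main} has a solution $u\in C^{1,\alpha}_{\rm loc}(M^\circ)$ such that
\begin{equation}\label{asymp}
\lim_{x\to\del M}\Big(u+\ln r-\frac12\ln\frac{n-1}{\psi}\Big)=0,
\end{equation}
where $r$ is the distance to $\del M$. In particular $e^{2u}g$ is complete. Moreover:
\begin{enumerate}
\item If $\Sigma$ is star-shaped, $u$ is the only solution tending to $+\infty$ at $\del M$.
\item If $n\leq4$, then $u\in C^{2,\alpha}_{\rm loc}(M^\circ)$, and $u\in C^\infty(M^\circ)$ when $\Sigma$ is smooth.
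\item If $\Sigma$ is smooth and $n$ is arbitrary, $u$ is smooth outside a compact subset of $M^\circ$ of measure zero.
\end{enumerate}
\end{thm}

For example, if $n\le4$ then $M^\circ$ carries a smooth complete conformal metric with $\tr\Ric^3=-1$. Uniform ellipticity alone does not explain this regularity. General uniformly elliptic equations have nonclassical solutions in dimension five \cite{NTV}, and according to a recent preprint of Kim \cite{Kim} also in dimension four. We use the fact that the linearization of \eqref{main} has leading coefficients $I+(n-2)P$, with $P\geq0$ and $\tr P=1$. For $n=3$ these fall under the classical theory of Cordes \cite{Cordes}. For $n=4$ they do not, and we combine his weighted inequality with the symmetry of third derivatives.

Some restriction on the dimension is necessary.

\begin{thm}\label{singular}
Let $n\geq9$ and $1\leq k\leq n$, and let $N$ be a closed hyperbolic $(n-5)$-manifold. There is a smooth positive symmetric function $f$ on $\Gamma_k^+$, homogeneous of degree one, with all $\del_if>0$, and equal to $\sigma_k^{1/k}$ outside an arbitrarily thin cone about $\one$, with the following property. For some smooth metric on $\overline{B^5}\times N$, the unique solution of $f(\lambda)=1$ with zero boundary values is not $C^2$ in the interior. For another smooth metric, the same is true of the solution with infinite boundary values.
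\end{thm}

So in these dimensions concavity is essential to the smoothness in both theorems of \cite{GSW}. Our singularity is a modification of the one that Nadirashvili, Tkachev and Vl\u adu\c t \cite{NTV} built from Cartan's cubic. Nadirashvili and Vl\u adu\c t \cite{NV} used the same cubic for equations in the Schouten tensor, where the ellipticity constant may be chosen as large as needed. For the Ricci tensor that constant is fixed by $n$. We do not settle the question of full regularity for $5\leq n\leq8$.

Section 2 rewrites the equation and proves a maximum principle. Section 3 contains the $C^{2,\alpha}$ estimate in dimensions three and four. Theorems \ref{dirichlet}, \ref{complete} and \ref{singular} are proved in sections 4, 5 and 6. Section 7 gives a partial result in dimension five.

\section{Setup for Theorem \ref{dirichlet}}

We identify symmetric tensors with endomorphisms using $g$. The conformal change formula is
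\begin{gather*}
W[u]:=-\Ric(e^{2u}g)=-\Ric(g)+L\nabla^2u+Q(du),\\
LX=(n-2)X+(\tr X)g,\qquad Q(p)=(n-2)(|p|^2g-p\otimes p).
\end{gather*}
Let $\Phi(\lambda)=\sup\{t:\lambda-t\one\in\mathcal U\}$. Since $\one\in\del\mathcal U$, this is finite and $\Phi(\one)=0$. The function $\Phi$ is symmetric and nondecreasing, $\Phi(\lambda+t\one)=\Phi(\lambda)+t$, and $\Sigma=\{\Phi=0\}$. As a function of symmetric matrices it therefore satisfies
\begin{equation}\label{lip}
\lambda_{\min}(X-Y)\leq\Phi(X)-\Phi(Y)\leq\lambda_{\max}(X-Y).
\end{equation}
If $\Sigma$ is smooth, its normal has nonnegative entries. It is then transverse to $\one$, and $\Phi$ is smooth. Equation \eqref{main} is the uniformly elliptic equation
\[
\Phi\big(\psi^{-1}e^{-2u}W[u]\big)=0 .
\]
A continuous function $u$ is a \emph{subsolution} if $\Phi(\psi^{-1}e^{-2u}W[\chi])\geq0$ at every interior local maximum of $u-\chi$, for all $\chi\in C^2$. Supersolutions are defined symmetrically, and a solution is both.

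\begin{prop}[Maximum principle]\label{mp}
Let $\Sigma$ be star-shaped. Let $u$ be a subsolution and $v$ a supersolution on an open set $\Omega\subset M^\circ$, one of them locally Lipschitz. Then $u-v$ is constant near any positive local maximum. Consequently, if $\limsup(u-v)\leq0$ at $\del\Omega$, then $u\leq v$ in $\Omega$.
\end{prop}

\begin{proof}
Near a positive local maximum of $w=u-v$ there is a constant $s$ with $\psi e^{2v}<s<\psi e^{2u}$. Since $\Sigma$ is star-shaped, $u$ is a subsolution and $v$ a supersolution there of the single equation $\Phi(W[\,\cdot\,]/s)=0$.

Work in a chart, and let the columns of $\sigma(x)$ form a smooth orthonormal frame. If $w-\chi$ has a strict local maximum at $x_1$, maximize $u(x)-v(y)-\chi(x)-|x-y|^2/2\e$ near $(x_1,x_1)$. The theorem of sums \cite[Theorem 3.2 and Example 3.6]{CIL} gives limiting jets $(p+D\chi,X+D^2\chi)$ of $u$ at $x$ and $(p,Y)$ of $v$ at $y$, with
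\[
\sigma(x)^TX\sigma(x)-\sigma(y)^TY\sigma(y)\leq C\e^{-1}|x-y|^2I\longrightarrow0 .
\]
The Lipschitz hypothesis bounds $p$. Subtracting the two viscosity inequalities, using \eqref{lip}, and letting $\e\to0$, we find
\[
\mathcal M^+(D^2w)+C(|Dw|+|Dw|^2)\geq0
\]
in the viscosity sense, where $\mathcal M^+$ is a Pucci operator. For large $A$, the function $e^{Aw}$ satisfies this inequality without the quadratic term. The strong maximum principle now applies.
\end{proof}

For $s>0$ set $\Phi_s(X)=s\Phi(I+X/s)$. This function satisfies \eqref{lip}, and
\begin{equation}\label{sdep}
\Phi_s(0)=0,\qquad|\Phi_s(X)-\Phi_{s'}(X)|\leq2|\ln(s/s')|\,|X|.
\end{equation}
For $u\in C^1$, equation \eqref{main} has the form
\begin{equation}\label{frozen}
\Phi_{s(x)}\big(L\nabla^2u+B(x)\big)=0,
\end{equation}
with $s=\psi e^{2u}$ and $B=Q(du)-\Ric(g)-sg$. The next lemma collects what the general theory says about \eqref{frozen}. Let $D_\rho$ denote a coordinate ball, or a half-ball at $\del M$. In the second case $u$ has smooth boundary values $\varphi$ on the flat part.

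\begin{lemma}\label{standard}
Let $u$ solve \eqref{frozen} in $D_1$, with $B$ continuous and $\ln s$ Lipschitz. Then, for some $\alpha>0$,
\[
\|u\|_{C^{1,\alpha}(D_{1/2})}\leq C\big(\|u\|_\infty+\|B\|_\infty+\|\varphi\|_{C^2}\big),
\]
where $C$ depends only on bounds for $g$ and on the Lipschitz constant of $\ln s$. If $B$ is H\"older continuous, then at each point $x_0$ of the flat part of $D_{1/2}$ the function $u$ has a second order Taylor expansion, with uniform error $O(|x-x_0|^{2+\alpha})$ for some $\alpha>0$.
\end{lemma}

\begin{proof}
Add a variable $y$ and take $b>\|B\|_\infty$. The function $\tilde u=u(x)+by$ solves
\[
\Phi_s\big(L\nabla_x^2\tilde u+b^{-1}\tilde u_yB\big)+\tilde u_{yy}=0 .
\]
This operator $F(X,p,x)$ is uniformly elliptic and Lipschitz in $p$. By \eqref{sdep}, $F(0,0,x)=0$ and $|F(X,0,x)-F(X,0,x')|\leq C|x-x'||X|$. Under these conditions the interior $C^{1,\alpha}$ estimate is \cite[Theorem 2.1]{Sw}, and the boundary estimate is \cite[Theorem 1.1]{SS}. If $B\in C^\gamma$, then also
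\[
|F(X,p,x)-F(X,p,x')|\leq C|x-x'|^\gamma(|X|+|p|),
\]
and the expansion is \cite[Theorem 1.2]{SS}. None of these results requires concavity. Here and below, interior and boundary estimates are combined in the usual way, as in \cite[Propositions 2.3 and 2.4]{MS}.
\end{proof}

\section{The estimate in dimensions three and four}

Let $\mathcal F$ be the class of functions $F$ on symmetric matrices with $F(0)=0$ and
\[
\lambda_{\min}(L(X-Y))\leq F(X)-F(Y)\leq\lambda_{\max}(L(X-Y)).
\]
This class is convex. Up to an additive constant, it is preserved by translation and by mollification. If $F\in\mathcal F$ is smooth, then
\begin{equation}\label{coeff}
F'=I+(n-2)P,\qquad P\geq0,\quad\tr P=1 .
\end{equation}

\begin{lemma}\label{pointwise}
Let $n\in\{3,4\}$. If $F\in\mathcal F$ and $u$ are smooth and $F(D^2u)=0$, then $|D\Delta u|^2\leq\frac12|D^3u|^2$.
\end{lemma}

\begin{proof}
At a given point choose axes in which $F'(D^2u)=\diag(a_i)$. By \eqref{coeff},
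\[
1\leq a_i\leq3,\qquad\sum a_i=2n-2,\qquad\sum a_i^2\leq n(n-1).
\]
Differentiating the equation gives $\sum_ia_iu_{iik}=0$, so $\Delta u_k=\sum_i(1-a_i/2)u_{iik}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
(\Delta u_k)^2\leq\frac13\Big[\sum_i\Big(1-\frac{a_i}2\Big)^2+2\Big(1-\frac{a_k}2\Big)^2\Big]\Big(u_{kkk}^2+3\sum_{i\neq k}u_{iik}^2\Big).
\end{equation}
The square bracket is at most $2-n+\frac{n(n-1)}4+\frac12\leq\frac32$. Since $D^3u$ is symmetric, the sum over $k$ of the last factor is at most $|D^3u|^2$.
\end{proof}

The following inequality goes back to Cordes \cite{Cordes}. We include a proof because the constant matters.

\begin{lemma}\label{cordes}
For $v\in C_c^\infty(\R^n)$,
\[
\int|D^2v|^2|x|^{2-n}\leq\frac{2n-1}{n+1}\int(\Delta v)^2|x|^{2-n}.
\]
\end{lemma}

\begin{proof}
Write $v-v(0)=rh(t,\omega)$, with $r=|x|=e^t$ and $\omega\in S^{n-1}$. Expand $h=\sum h_j(t)Y_j$ in orthonormal spherical harmonics, where $-\Delta_SY_j=(n-1+\mu_j)Y_j$. Each $\mu_j$ is $1-n$, or $0$, or at least $n+1$. The functions $h_j'$, $h_j''$ and $\mu_jh_j$ decay exponentially as $t\to\pm\infty$. Hence
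\begin{align*}
\int(\Delta v)^2r^{2-n}&=\sum\int(h_j''+nh_j'-\mu_jh_j)^2dt\\
&=\sum\int\big(h_j''^2+(n^2+2\mu_j)h_j'^2+\mu_j^2h_j^2\big)dt\geq\sum\mu_j^2\int h_j^2\,dt.
\end{align*}
Next, $|D^2v|^2-(\Delta v)^2=\operatorname{div}V$ with $V=D^2v\,Dv-\Delta v\,Dv$, and
\[
x\cdot V=\nabla_Sh_t\cdot\nabla_Sh-\big(\Delta_Sh+(n-1)(h+h_t)\big)(h+h_t).
\]
Integrating by parts,
\[
\int(\operatorname{div}V)r^{2-n}=(n-2)\int\frac{x\cdot V}{r^n}=(n-2)\sum\int\big(\mu_jh_j^2-(n-1)h_j'^2\big)dt .
\]
Since $\mu_j\leq\mu_j^2/(n+1)$, the lemma follows.
\end{proof}

\begin{prop}\label{interior}
Let $n\in\{3,4\}$. There are absolute constants $\alpha,C>0$ such that every bounded viscosity solution of $F(D^2u)=0$ in $B_1$, with $F\in\mathcal F$, satisfies
\[
\|u\|_{C^{2,\alpha}(B_{1/2})}\leq C\|u\|_{L^\infty(B_1)}.
\]
\end{prop}

\begin{proof}
Suppose first that $F$ and $u$ are smooth. Let $\eta\in C_c^\infty(B_1)$ be a cutoff function equal to $1$ on $B_{3/4}$, and put $E_j=\int_{B_1}\eta^{2j}|D^ju|^2$. Lemma \ref{pointwise} gives
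\[
\tfrac12|D^3u|^2\leq|D^3u|^2-|D\Delta u|^2=\del_i\big(u_{ijk}u_{jk}-u_{ik}\Delta u_k\big),
\]
so $E_3\leq CE_2$. Integration by parts gives $E_j\leq C(E_{j-1}E_{j+1})^{1/2}+CE_{j-1}$ for $j=1,2$. Therefore $E_3\leq CE_0$.

We now use the hole-filling method. For $x_0\in B_{1/2}$ let
\[
J(\rho)=\int_{B_\rho(x_0)}|D^3u|^2|x-x_0|^{2-n}.
\]
Given $\rho\leq\frac18$, let $\eta_\rho$ be a standard cutoff between $B_\rho(x_0)$ and $B_{2\rho}(x_0)$. Let $l_k$ be the affine function such that $u_k-l_k$ and its gradient have mean zero on the annulus between these balls. Apply Lemma \ref{cordes} to $\eta_\rho(u_k-l_k)$ and sum over $k$. Using Lemma \ref{pointwise} in $B_\rho(x_0)$ and the Poincar\'e inequality in the annulus, we get
\[
J(\rho)\leq\tfrac75\cdot\tfrac12J(\rho)+C\big(J(2\rho)-J(\rho)\big).
\]
It follows that $J(1/8)\leq CE_3$, and that $J(\rho)\leq\vartheta J(2\rho)$ for a fixed $\vartheta<1$. Thus
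\[
\int_{B_\rho(x_0)}|D^3u|^2\leq C\rho^{n-2+2\alpha}\|u\|_\infty^2,
\]
and Morrey's lemma gives the estimate.

In general, choose smooth $F_j\in\mathcal F$ converging uniformly to $F$, and smooth $\varphi_j$ converging uniformly to $u$ on $\del B_{3/4}$. Join $F_j$ to the linear operator $\frac{2n-2}n\tr$ by a segment in $\mathcal F$. Along this segment, smooth solutions in $B_{3/4}$ with boundary values $\varphi_j$ are bounded in $C^{2,\alpha'}(\overline B_{3/4})$ for some $\alpha'>0$, by the estimate just proved and \cite[Theorem 1.2]{SS}. The continuity method therefore gives smooth solutions of $F_j(D^2u_j)=0$ with $u_j=\varphi_j$ on $\del B_{3/4}$. By the maximum principle $u_j\to u$ uniformly, and the interior estimate passes to the limit.
\end{proof}

\section{Proof of Theorem \ref{dirichlet}}

By \cite{GSW}, the conformal class of $g$ contains a metric, smooth up to the boundary, with negative Ricci curvature. The statements of Theorems \ref{dirichlet} and \ref{complete} are unaffected by a conformal change of $g$. So in this section and the next we assume $\Ric(g)<0$.

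For $0<t\leq1$ consider
\begin{equation}\label{path}
\Phi_{ts}\big(L\nabla^2u+t(Q(du)-\Ric(g)-sg)\big)=(1-t)u,\qquad s=\psi e^{2u}.
\end{equation}
For $t=1$ this is \eqref{main}. The right side can be absorbed into $B$, so \eqref{path} also has the form \eqref{frozen}.

\begin{lemma}\label{C0}
There is $C_0>0$, independent of $t$, such that every solution of \eqref{path} satisfies $u\leq C_0$ at interior local maxima and $u\geq-C_0$ at interior local minima.
\end{lemma}

\begin{proof}
Use a constant test function and \eqref{lip}. At a positive local maximum this gives $\psi e^{2u}\leq\lambda_{\max}(-\Ric(g))$. At a negative local minimum it gives $\psi e^{2u}\geq\lambda_{\min}(-\Ric(g))$.
\end{proof}

\begin{prop}\label{C1}
Let $u\in C^1(D_1)$ solve \eqref{path}, with $u=t\varphi$ on the flat part of $D_1$ if there is one. Then $\|u\|_{C^{1,\alpha}(D_{1/4})}$ is bounded in terms of $\|u\|_\infty$, $g$, $\psi$ and $\varphi$, independently of $t$ and $\Sigma$.
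\end{prop}

\begin{proof}
By \eqref{lip}, $u$ satisfies the two Pucci inequalities with right sides $\pm C(1+|Du|^2)$. Bounded solutions of such inequalities satisfy a $C^\gamma$ estimate up to the boundary \cite[Theorem 2]{Si}, which we use in $D_{3/4}$.

Let $x_0$ maximize $(\frac12-|x|)|Du|$ on $\overline D_{1/2}$, and put $R=|Du(x_0)|$. Suppose that the maximum is at least $2$. Then $\tilde u(y)=u(x_0+y/R)-u(x_0)$ satisfies $|D\tilde u|\leq2$ on the part of its domain where $|y|\leq1$. There it solves an equation \eqref{frozen} in which $B$ and the Lipschitz constant of $\ln s$ are bounded. Lemma \ref{standard} bounds $\tilde u$ in $C^{1,\alpha}$ near $0$. Since $|D\tilde u(0)|=1$ and $|\tilde u|\leq CR^{-\gamma}$, this bounds $R$. Hence $Du$ is bounded in $D_{3/8}$, and Lemma \ref{standard} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dirichlet}]
Given $v\in C^1(M)$, put $s=\psi e^{2v}$ and consider
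\[
\Phi_s\big(L\nabla^2w+Q(dv)-\Ric(g)-sg\big)=w-v,\qquad w|_{\del M}=\varphi.
\]
Divide the equation by $s$. In a chart, $D^2w$ then enters only through $\sigma^TD^2w\,\sigma$, where $\sigma$ is an orthonormal frame divided by $\sqrt s$ and so is Lipschitz. The equation is strictly monotone in $w$. The comparison argument of \cite[Section 3]{CIL} therefore applies near any interior maximum point. Large positive and negative constants are barriers. So are $\varphi\pm C(1-e^{-Ar})$ in a collar, for a smooth extension of $\varphi$ and large $A$ and $C$. Perron's method gives a unique solution $w=\mathcal Tv$.

By Lemma \ref{standard} and the stability of viscosity solutions, $\mathcal T:C^1(M)\to C^1(M)$ is compact and continuous. If $u=t\mathcal Tu$ with $0<t\le 1$, then $u$ solves \eqref{path} with boundary values $t\varphi$. Such $u$ are bounded in $C^1(M)$, by Lemma \ref{C0} and Proposition \ref{C1}. The Leray--Schauder theorem gives a fixed point $u\in C^{1,\alpha}(M)$, which solves \eqref{main}. Uniqueness for star-shaped $\Sigma$ follows from Proposition \ref{mp}.

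Now let $n\leq4$. Regarding $u$ and $du$ as known H\"older functions, write \eqref{frozen} in a chart as $F(D^2u,x)=0$. By \eqref{sdep},
\[
|F(X,x)-F(X,x')|\leq C|x-x'|^\alpha(1+|X|).
\]
In coordinates orthonormal at $x_0$, every operator $F(\cdot+H,x_0)-F(H,x_0)$ belongs to $\mathcal F$, so it has the estimate of Proposition \ref{interior}. These are the hypotheses of Caffarelli's perturbation theorem \cite[Theorem 8.1]{CC}, which gives interior $C^{2,\alpha}$ estimates after decreasing $\alpha$. Together with the boundary expansion in Lemma \ref{standard}, they give $u\in C^{2,\alpha}(M)$. If $\Sigma$ is smooth, Schauder theory gives $u\in C^\infty(M)$.
\end{proof}

\section{Proof of Theorem \ref{complete}}

As in \cite{LN,GSW}, we let the boundary values tend to infinity. Our barriers satisfy matrix inequalities, so they work for all $\Sigma$ at once. Indeed, let $u$ be a solution and $v\in C^2$. If $W[v]\geq\psi e^{2v}g$, then $v-u$ has no positive interior local maximum, since at such a point \eqref{lip} would give $\Phi(\psi^{-1}e^{-2u}W[v])>0$. Likewise, if $W[v]\leq\psi e^{2v}g$, then $u-v$ has no positive interior local maximum. Put $\omega=\frac12\ln\frac{n-1}\psi$.

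\begin{lemma}\label{barriers}
There is $\delta>0$ such that every solution $u\geq-C_0$ of \eqref{main} on $M^\circ$ has the following properties.
\begin{enumerate}
\item $u\leq\omega+\ln\big(\frac1r+\frac1{\delta-r}\big)$ for $0<r<\delta$.
\item If $0<\e<\delta$ and $\liminf(u-\omega)\geq-\ln\e$ at $\del M$, then
\[
u\geq\omega-\ln(r+\e)-\delta^{-3/2}(r+\e)\qquad\text{for }r+\e\leq\delta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In a collar, a function $v=\omega+V(r)$ satisfies $\psi e^{2v}=(n-1)e^{2V}$ and
\[
W[v]=(n-1)V''dr^2+\big(V''+(n-2)V'^2\big)(g-dr^2)+O(1+|V'|).
\]
For (1), let $\rho=r-\e\in(0,\delta)$ and $V=\ln(\frac1\rho+\frac1{\delta-\rho})$. Then
\[
V'^2\leq V''=e^{2V}-\frac2{\rho(\delta-\rho)},\qquad1+|V'|\leq\frac{2\delta}{\rho(\delta-\rho)} .
\]
So $W[v]\leq\psi e^{2v}g$ if $\delta$ is small. Since $v$ is infinite at both ends, $u\leq v$. Now let $\e\to0$.

For (2), let $\rho=r+\e\leq\delta$, $A=\delta^{-3/2}$ and $V=-\ln\rho-A\rho$. Then $V'^2\geq V''=\rho^{-2}$, so $W[v]\geq\psi e^{2v}g$ provided that
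\[
1-e^{-2A\rho}\geq C\rho(1+A\rho).
\]
The left side is at least $\frac12\min(1,A\rho)$. The right side is at most $2C\rho$ if $A\rho\leq1$, and at most $2C\delta^{1/2}$ otherwise. So the inequality holds for small $\delta$. For small $\delta$ we also have $v\leq-C_0$ where $\rho=\delta$. Hence $v\leq u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complete}]
Let $u_j$ be a solution from Theorem \ref{dirichlet} with boundary value $j\geq0$. By Lemmas \ref{C0} and \ref{barriers}(1), the $u_j$ are at least $-C_0$ and are locally uniformly bounded in $M^\circ$. By Proposition \ref{C1}, a subsequence converges to a solution $u\in C^{1,\alpha}_{\rm loc}$. Lemma \ref{barriers}, with $\e=e^{\max\omega-j}$, gives \eqref{asymp}. The same two lemmas give \eqref{asymp} for any solution tending to $+\infty$ at $\del M$, so (1) follows from Proposition \ref{mp}. Statement (2) is the interior regularity proved in section 4.

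For (3) we use Savin's theorem \cite{Savin}: a viscosity solution of a smooth uniformly elliptic equation which is uniformly close enough to a smooth solution is smooth in the interior. The following consequence is what we need. Suppose that $w_j$ solves a smooth uniformly elliptic equation $F_j=0$ in a ball, that $F_j\to F_\infty$ locally smoothly, and that $w_j$ converges uniformly to a smooth solution $w$ of $F_\infty=0$. Then $w_j$ is smooth near the center for large $j$. Indeed, on a small ball the linearized Dirichlet problem at $w$ is invertible. The implicit function theorem gives smooth solutions of $F_j=0$ converging smoothly to $w$, and Savin's theorem applies.

If $x_j\to\del M$, dilate about $x_j$ by $1/r(x_j)$. By \eqref{asymp}, a subsequence of $u+\ln r(x_j)$ converges to $-\ln y_n+\text{const}$ on a flat half-space. So $u$ is smooth near $\del M$. Next, as a solution of Pucci inequalities with locally bounded right sides, $u$ has a second order Taylor polynomial $p$ at almost every point \cite[Section 3]{CCKS}. Taking such a point as the origin, apply the statement above to $\rho^{-2}(u-p)(\rho y)$, which tends to $0$ with $\rho$. So $u$ is smooth near almost every point, and (3) follows.
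\end{proof}

\section{Proof of Theorem \ref{singular}}

Let $K=n-2\geq7$ and $m=n-5$. For $z\in\R^n$ let $\bar z$ be the mean of its entries, and let $z^\circ=z-\bar z\one$. We first write down a singular metric, and then construct a function $f$ which is constant on its Ricci eigenvalues.

\subsection*{The model}
Identify $\R^5$ with the traceless symmetric $3\times3$ matrices, on which $SO(3)$ acts irreducibly by conjugation. The orbits in $S^4$ form Cartan's isoparametric family. They are the level sets of the distance $\theta\in[0,\pi/3]$ from a focal surface, and their principal curvatures are $\cot(\theta+j\pi/3)$, $j=0,1,2$. The function $c=\cos3\theta$ is a spherical harmonic of degree three. In this section $r$ denotes distance from the origin. Put
\[
U_0=r^2h(c),\qquad h(c)=c+\frac{c^3}{50}.
\]
The example of \cite{NTV} is $r^2c$. The cubic correction is what allows $K=7$.

Write $\phi(\theta)=h(\cos3\theta)$. The eigenvalues of $D^2U_0$ are the three numbers $2\phi+\phi_\theta\cot(\theta+j\pi/3)$ and the two eigenvalues of
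\[
S=\begin{pmatrix}2\phi&\phi_\theta\\\phi_\theta&2\phi+\phi_{\theta\theta}\end{pmatrix}.
\]
Let $\mu(c)$ be the eigenvalue with $j=1$, and let $T(c)=\Delta U_0$.

\begin{lemma}\label{model}
For $|c|<1$, the eigenvalue $\mu$ is simple and is the third in increasing order, and
\[
-13<T'<0,\qquad T'+K\mu'>0.07 .
\]
At $c=\pm1$ the eigenvalues are $2h$, three times, and $2h\mp9h'$, twice. The variance of the three eigenvalues which meet there has nonzero derivative in $c$.
\end{lemma}

\begin{proof}
Let $y=\cos(\theta+\pi/3)$ and $x=4y^2\in[0,1]$, so that $c=y(3-x)$. Then
\begin{gather*}
T=10h+9(1-c^2)h''-18ch'=-6.92c-1.96c^3,\\
\mu=2h-3h'y(1-x),\qquad\mu'=h'\,\frac{1+x}{1-x}-3h''y(1-x).
\end{gather*}
Using $c^2\leq9x/4$ and $0\leq cy\leq3x/4$, we get
\begin{align*}
T'+7\mu'&\geq-6.92-5.88c^2+7(1+2x+2x^2)+0.42c^2-1.89x\\
&\geq0.08-0.175x+14x^2>0.07 .
\end{align*}
In particular $\mu'>0$, so the bound holds for every $K\geq7$.

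For $|c|<1$ we have $\phi_\theta\neq0$, so $\mu$ lies strictly between the eigenvalues with $j=0$ and $j=2$. The number $d=2h-\mu$ has the sign of $c$, and $|d|\leq\frac32h'|c|$. Since $\phi_{\theta\theta}=-c(9h'-1.08(1-c^2))$, we have $d(d+\phi_{\theta\theta})\leq0$. Thus $\det(S-\mu I)\leq-\phi_\theta^2<0$, and $\mu$ also lies strictly between the eigenvalues of $S$.

At $\theta=0$ we have $\phi_\theta=0$ and $\phi_{\theta\theta}=-9h'(1)$. Nearby, the three eigenvalues which meet are $2h(1)$ and $2h(1)\pm3\sqrt3h'(1)\theta$, up to errors $O(\theta^2)$. Since $1-c\sim9\theta^2/2$, the last claim follows at $c=1$. The case $c=-1$ follows because $U_0$ is odd.
\end{proof}

On $\mathbb H^5\times N$, for a function $\eta$ on $\mathbb H^5$, let
\[
g_\eta=g_{\mathbb H^5}+w^2g_N,\qquad w=e^\eta\cosh r .
\]
The endomorphism $-g_\eta^{-1}\Ric(g_\eta)$ is block diagonal. Its blocks along $\mathbb H^5$ and $N$ are
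\begin{equation}\label{warp}
4I+m\frac{\nabla^2w}w\qquad\text{and}\qquad\Big(\frac{\Delta_{\mathbb H^5}w}w+(m-1)\frac{1+|dw|^2}{w^2}\Big)I .
\end{equation}
The metric $g_0$ is hyperbolic, and $(\sech^2r)g_0$ is the product of a hemisphere with $N$.

Let $A_1,A_2$ be large constants. Define a constant $\eta_\e$ by $(m-1)(e^{-2\eta_\e}-1)=A_2\e$, and put
\[
U=r^2h(c)+A_1r^4,\qquad\hat g_\e=e^{2\e U}g_{\eta_\e},\qquad-\hat g_\e^{-1}\Ric(\hat g_\e)=(n-1)I+\e Z .
\]
Use the orthonormal frame given by the $r$ and $\theta$ directions, the principal directions of the orbits, and the directions along $N$. The entries of $Z$ are then smooth functions of $(\e,q,\theta)$, where $q=r^2$, including at $\e=0$, at $q=0$ and at $\theta=0,\pi/3$. Reflection of $\theta$ about an endpoint replaces $Z$ by a conjugate matrix. By Whitney's theorem on even functions, smooth spectral invariants of $Z$ are therefore smooth in $(\e,q,c)$.

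Let $\Pi$ be the projection onto $TN$. At $\e=0$, with derivatives taken in $g_0$,
\[
Z=L\nabla^2U-2(n-1)UI+A_2(\sech^2r)\Pi .
\]
Hence at $\e=q=0$,
\begin{align*}
Z&=\diag\big(KD^2U_0+TI_5,\ (T+A_2)I_m\big),\\
\del_qZ&=A_1\diag\big(12K+28,\ (4K+28)I_4,\ 28I_m\big)-A_2\Pi+O(1),
\end{align*}
where the last term does not depend on $A_1$ or $A_2$. Fix $A_1$ so that the $\mathbb H^5$ block of $\del_qZ$ is positive definite. For large $A_2$, the eigenvalue of $Z$ along $N$ is larger than the other five.

For a vector in $\R^n$, let $\zeta$ be its third smallest entry, $\beta$ the mean of its five smallest entries, and $\nu$ the mean of the rest. Evaluate these on the eigenvalues of $Z$. By Lemma \ref{model}, at $\e=q=0$ and $|c|<1$,
\begin{equation}\label{signs}
\del_c(\zeta,\beta,\nu)=(x_1,-x_2,-x_3),\qquad\del_q(\zeta,\beta,\nu)=(y_1,y_2,-y_3),
\end{equation}
with all $x_i,y_i>0$. Moreover $x_1>0.07$, $x_3<13$, $y_1\leq C(A_1)$ and $y_3\geq A_2-C(A_1)$. Fix $A_2$ so large that $x_1y_3>x_3y_1$ for all $|c|<1$. The signs for $\beta$ and $\nu$ in \eqref{signs} also hold at $c=\pm1$.

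\subsection*{Construction of $f$}
Call a function $\Psi$ \emph{equivariant} if $\Psi(z+t\one)=\Psi(z)+t$. The next lemma is a variant of the extension arguments used for singular solutions in \cite{NTV,NV}.

\begin{lemma}\label{extend}
Let $E\subset\R^n$ be compact, and suppose that the difference of any two distinct points of $E$ has entries of both signs. Let $\tilde\Psi$ be smooth and equivariant near $E+\R\one$, with $\tilde\Psi=0$ and all $\del_i\tilde\Psi>0$ on $E$. Then there is a smooth equivariant function $\Psi$ on $\R^n$ with $\inf\del_i\Psi>0$, such that $\Psi=\tilde\Psi$ near $E$ and $\Psi(z)=\bar z$ for large $|z^\circ|$.
\end{lemma}

\begin{proof}
Let $p_\tau(z)=(1-\tau)\max_iz_i+\tau\bar z$. For small $\tau>0$ and a small compact neighborhood $E'$ of $E$,
\[
\tilde\Psi(z)-\tilde\Psi(z')\leq p_\tau(z-z')\qquad(z,z'\in E').
\]
For nearby pairs this follows from $\del_i\tilde\Psi\geq\tau/n$ and $\sum\del_i\tilde\Psi=1$. For the other pairs it follows from the hypothesis on $E$, by compactness.

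The function $\min_{z'\in E'}(\tilde\Psi(z')+p_\tau(z-z'))$ is thus an equivariant extension of $\tilde\Psi|_{E'}$, with partial derivatives at least $\tau/n$. Truncate it above and below by the functions $\bar z\pm(C-|z^\circ|/2n)_+$, with $C$ so large that nothing changes on $E'$. Mollify the result, and glue it to $\tilde\Psi$ near $E$ with a cutoff function of $z^\circ$. If the mollification is fine enough, the partial derivatives keep a positive lower bound.
\end{proof}

Let $f_0=(\sigma_k/\binom nk)^{1/k}$, so that $f_0(\one)=1$ and $\del_if_0(\one)=1/n$.

\begin{prop}\label{local}
There are $r_0,C>0$ with the following property. For every small $\e>0$ there is a smooth symmetric function $f$ on $\Gamma_k^+$, homogeneous of degree one, with all $\del_if>0$, such that
\begin{enumerate}
\item $|f-f_0|\leq C\e f_0$, and $f=f_0$ where $|\lambda^\circ|\geq C\e f_0$;
\item $f(\lambda(\hat g_\e))=n-1$ for $0<r\leq r_0$.
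\end{enumerate}
\end{prop}

\begin{proof}
Let $\ell=f_0/(n-1)$. We look for $f$ in the form
\[
f(\lambda)=f_0(\lambda)+\e\ell(\lambda)\,G_\e\Big(\frac{\lambda^\circ}{\e\ell(\lambda)}\Big),
\]
and we put $\Psi_\e(z)=\bar z+G_\e(z^\circ)$. Then (2) says that $\Psi_\e(\kappa)=0$, where
\[
\kappa(\e,q,c)=\frac{\lambda^\circ+(f_0(\lambda)-n+1)\one}{\e\ell(\lambda)},\qquad\lambda=\lambda(\hat g_\e).
\]
The entries of $\kappa$ are the eigenvalues of a linear combination of $Z$ and $I$, whose coefficients are smooth in $(\e,q,c)$. At $\e=0$ this combination is $Z$.

Let $E$ be the set of all permutations of the vectors $\kappa(0,0,c)$. As $c$ increases, $\zeta$ strictly increases and the sum of the entries strictly decreases. Entrywise inequalities are preserved by sorting, so $E$ satisfies the hypothesis of Lemma \ref{extend}. In particular, for $z\in E$ the vector $z^\circ$ determines both $z$ and $c$.

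We first construct $\Psi_\e$ near a point $z_0\in E$ with parameter $c_0$. Suppose $|c_0|<1$. The cross product of the two vectors in \eqref{signs} is
\[
(x_2y_3+x_3y_2,\ x_1y_3-x_3y_1,\ x_1y_2+x_2y_1),
\]
and its entries are positive. So $\xi_1=\zeta-\beta$ and $\xi_2=\nu-\beta$, evaluated on $\kappa$, are local coordinates in the $(q,c)$ plane. Along $\kappa$ we therefore have $\beta=H_\e(\xi_1,\xi_2)$, with $H$ smooth in all three variables. The function
\begin{equation}\label{patch}
\beta-H_\e(\xi_1,\xi_2)
\end{equation}
is smooth and equivariant near $z_0$, and vanishes along $\kappa$. At $\e=0$ its differential at $z_0$ is a combination of $d\zeta,d\beta,d\nu$. The coefficients have sum one and are proportional to the cross product. So all its partial derivatives are positive.

Suppose $c_0=\pm1$. Keep $\xi_2$, and let $\xi_1$ be the variance of the three entries which meet at $z_0$. At this point $\del_c\xi_1\neq0$, $\del_q\xi_1=0$ and $\del_q\xi_2<0$, so we again obtain a function \eqref{patch}. Since $d\xi_1=0$ at $z_0$, its differential there is $(y_3\,d\beta+y_2\,d\nu)/(y_2+y_3)$. Again all partial derivatives are positive.

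Combine finitely many of these functions using a partition of unity in $z^\circ$. We get a smooth equivariant family $\tilde\Psi_\e$ near $E$, which vanishes at all permutations of $\kappa(\e,q,c)$ for small $\e$ and $q$. At $\e=0$ the local functions all vanish on $E$, so $\del_i\tilde\Psi_0>0$ on $E$. Extend $\tilde\Psi_0$ to $\Psi$ by Lemma \ref{extend}. Let $\Psi_\e$ be the average over permutations of $\Psi+\chi(\tilde\Psi_\e-\tilde\Psi_0)$, where $\chi(z^\circ)$ is a cutoff function equal to $1$ near $E$.

For small $\e$, the functions $G_\e$ have a common compact support and are bounded in $C^1$, and $\del_i\Psi_\e$ has a uniform positive lower bound. This gives (1) and (2). Finally, in the cone where $f$ differs from $f_0$ we have $\del_if=\del_i\Psi_\e+O(\e)>0$.
\end{proof}

Extend $f$ by zero outside $\Gamma_k^+$. The function $\e U$ is $C^{1,1}$ and solves $f=n-1$ almost everywhere in $\{r\leq r_0\}$, so it is a viscosity solution. It is not $C^2$ at $r=0$, since $T$ is not constant. Its boundary values are smooth, and can be absorbed into the background metric. After multiplying $f$ and the metric by constants, this proves the part of Theorem \ref{singular} with zero boundary values.

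\subsection*{The complete metric}
We now perturb the conformal class away from $\{r\leq2r_0\}$. The aim is to make the complete solution cross $\e U$ in a way that no $C^2$ solution can.

Let $\Delta$ be the Laplacian of $g_0$. Separation of variables gives smooth solutions $J_0(r)$ and $J_3(r)c$ of $\Delta z=nz$, with $J_0(0)=1$ and $J_3>0$ for $r>0$. For $|a|\leq1$ put $z=\chi(r)(aJ_0+J_3c)$, where $\chi$ has compact support and equals $1$ for $r\leq2r_0$. Define $\eta$ by
\[
\tanh r\,\del_r\eta+\big(n-(m-1)\sech^2r\big)\eta=-\frac{n-1}m(\Delta-n)z,\qquad\eta=0\text{ for }r\leq2r_0,
\]
and let $v=z-\frac m{n-1}\eta$. For large $r$, $\eta$ is an affine function of $c$ times $\coth^6r\,\sech^nr$. So $\eta$ and $v$ are smooth on the closed hemisphere and vanish on its boundary.

Let $b>0$ be small. Take $\e=b^2$ in Proposition \ref{local}, and set $g^a=g_{\eta_\e+b\eta}$. The metric $(\sech^2r)g^a$ is smooth on $\overline{B^5}\times N$. By \eqref{warp}, the derivative at $b=0$ of minus the scalar curvature of $e^{2bv}g^a$ is
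\[
2(n-1)(\Delta-n)v+2m\big(\Delta\eta+\tanh r\,\del_r\eta-(m-1)\eta\sech^2r\big)=0 .
\]
Thus $\lambda(e^{2bv}g^a)=(n-1)\one+O(b)$, and its mean is $n-1+O(b^2)$. By Proposition \ref{local}(1), $f(\lambda(e^{2bv}g^a))=n-1+O(b^2)$ uniformly.

Let $e^{2u_a}g^a$ be the complete solution of $f=n-1$ given by Theorem \ref{complete}. Since $f(\one)=1+O(\e)$, \eqref{asymp} shows that $u_a$ tends to a constant of size $O(b^2)$ as $r\to\infty$. By homogeneity, $bv+Cb^2$ is a supersolution and $bv-Cb^2$ a subsolution. Proposition \ref{mp} gives
\begin{equation}\label{close}
|u_a-bv|\leq Cb^2 .
\end{equation}

By uniqueness $u_a$ is $SO(3)$-invariant. It is also constant along $N$. Otherwise $u_a(x,y)-u_a(x,y')$ would have a positive maximum on $\mathbb H^5\times N\times N$. Lifting to $\mathbb H^5\times\mathbb H^m$, the function $u_a-u_a\circ\iota$ would then attain a positive maximum for some isometry $\iota$ of $\mathbb H^m$. By Proposition \ref{mp} it would be constant, although it tends to zero as $r\to\infty$. So $u_a$ is a function of $(r,\theta)$.

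By Proposition \ref{C1}, \eqref{close} and uniqueness, $u_a(0)$ is continuous in $a$. It equals $ab+O(b^2)$. We may therefore choose $a=O(b)$ so that $u=u_a$ vanishes at $r=0$.

On compact subsets of $\{r<2r_0\}$, $u$ is $O(b)$ and is bounded in $C^{1,\alpha}$. By interpolation $|du|=O(b^\gamma)$ for some $\gamma>0$. In \eqref{frozen} we have $|B|\leq C(b+|du|^2)$, so Lemma \ref{standard} bounds the $C^{1,\alpha}$ norm by $C(b+b^{2\gamma})$. After finitely many repetitions this norm is $O(b)$. With \eqref{close}, it follows that $w=u-\e U$ satisfies
\[
b^{-1}w\longrightarrow J_3(r)\cos3\theta\qquad\text{in }C^1(\{r\leq r_0\})\text{ as }b\to0 .
\]
Hence for small $b$ there is $\theta_0$ such that
\begin{equation}\label{arc}
w(r_0,\theta)>0\ \text{ for }\theta<\theta_0,\qquad w(r_0,\theta)<0\ \text{ for }\theta>\theta_0 .
\end{equation}

Suppose that $u$ is $C^2$. Since $SO(3)$ acts irreducibly, $u=\tau r^2+o(r^2)$ for some $\tau$. We claim that $|\tau|<\e h(1)$. If $\tau\geq\e h(1)$, then on the ray $\theta=0$ the matrix $2\tau I-\e D^2U_0$ is nonnegative and nonzero, by Lemma \ref{model}. Then $W[u]$ at $r=0$ is strictly larger than the limit of $W[\e U]$ along this ray. This is impossible, because $f=n-1$ at both. The ray $\theta=\pi/3$ excludes $\tau\leq-\e h(1)$ in the same way. Consequently, for small $r>0$,
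\[
w(r,0)<0<w(r,\pi/3).
\]

Consider the sector $\{r\leq r_0,\ 0\leq\theta\leq\pi/3\}$. Both $u$ and $\e U$ solve the same equation over it. By Proposition \ref{mp}, every component of $\{w\neq0\}$ in the sector meets the arc $r=r_0$. By \eqref{arc}, there is a path in $\{w<0\}$ from the side $\theta=0$ to a point of the arc with $\theta>\theta_0$. There is also a path in $\{w>0\}$ from the side $\theta=\pi/3$ to a point of the arc with $\theta<\theta_0$. The endpoints of these paths interlace on the boundary of the sector, so the paths meet. This contradiction shows that $u$ is not $C^2$, and completes the proof of Theorem \ref{singular}. \qed

\section{Remarks on the remaining dimensions}

\begin{rmk}
Let $n=5$. The gradient of $\Phi$ has nonnegative entries with sum one, so $|D\Phi|^2\leq1$ for every $\Sigma$. If $\sup|D\Phi|^2<7/9$, the conclusions stated for $n\leq4$ in Theorems \ref{dirichlet} and \ref{complete} still hold. To see this, restrict $\mathcal F$ by the corresponding convex bound on $|P|^2$, so that $\sum a_i^2=11+9|P|^2<18$. In \eqref{CS}, replace $1-a_i/2$ by $1-\tau a_i$ and minimize over $\tau$. The constant becomes
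\[
\frac13\Big(7-\frac{(8+2a_k)^2}{\sum a_i^2+2a_k^2}\Big).
\]
This is uniformly less than $2/3$, because $64+32a_k-6a_k^2\geq90$ for $1\leq a_k\leq4$. The constant in Lemma \ref{cordes} is now $3/2$, so the rest of the proof is unchanged.
\end{rmk}

\begin{ques}
Let $5\leq n\leq8$. Is every solution of \eqref{main} smooth when $\Sigma$ is smooth?
\end{ques}

\end{document}
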